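\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\K{{\mathbb K}}
\def\E{{\mathbb E}}
\def\dD{{\mathcal D}}
\def\cS{{\mathcal S}}
\def\cP{{\mathcal P}}
\def\cT{{\mathcal T}}
\def\cM{{\mathcal M}}
\def\e{\varepsilon}
\def\one{{\mathbf 1}}
\DeclareMathOperator{\Cap}{cap}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Hardy-Rellich inequalities of every order with arbitrary weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $m\ge1$ and $n>2m$, we determine all real or complex distributions $W$ on $\R^n$ which satisfy the Hardy-Rellich inequality $|\langle W,|u|^2\rangle|\le C\|\nabla^mu\|_2^2$. They are exactly the $m$-th order derivatives of fields $\Gamma$ such that $|\Gamma|^2dx$ is dominated by the Riesz capacity. The case $m=1$ is the form boundedness theorem of Maz'ya and Verbitsky. More generally, we characterize the pointwise multipliers between any two Bessel potential spaces whose smoothness indices have opposite signs, for all integrability exponents in $(1,\infty)$, as well as their homogeneous analogues. The proofs rest on an identity which writes a test function as an average of products. As applications, we compute up to constants the relative form bound of an arbitrary potential with respect to $(-\Delta)^s$, and we treat power weights, domains and the hyperbolic space.
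\end{abstract}

\maketitle
\noindent
{\small {\bf 2020 MSC:} {\sl 26D10, 35A23, 46E35, 42B25, 35J10}}

\noindent
{\small {\bf Keywords:} {\sl Hardy-Rellich inequalities, polyharmonic operators, form boundedness, Sobolev multipliers, capacity}}

\section{Introduction}

Write $\dD_{2\ell}=\Delta^\ell$ and $\dD_{2\ell+1}=\nabla\Delta^\ell$. The inequalities of Hardy ($m=1$) and Rellich ($m=2$) are the first members of the family
\begin{equation}\label{HR}
\int_{\R^n}|\dD_mu|^2dx\ge c_{m,n}\int_{\R^n}\frac{|u|^2}{|x|^{2m}}\,dx,\qquad\forall\,u\in C_c^\infty(\R^n),\quad n>2m.
\end{equation}
Many methods have been devised to replace $|x|^{-2m}$ by other weights. Ghoussoub-Moradifam \cite{GM} use Bessel pairs for radial weights. Huang-Ye \cite{HY} obtain identities of all orders with general weights, and deduce that
\begin{equation}\label{HY}
\int|\dD_mu|^2dx\ge\int\frac{(-\Delta)^mf}{f}\,|u|^2dx\qquad\mbox{whenever $(-\Delta)^\ell f>0$ for $0\le\ell\le m-1$.}
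\end{equation}
See \cite{SYZ} for recent identities in $L^p$. Such formulae produce admissible weights, possibly of variable sign. They lead to the converse question: which weights are admissible? We study it for the two-sided inequality
\begin{equation}\label{main}
|\langle W,|u|^2\rangle|\le A\int_{\R^n}|\dD_mu|^2dx,\qquad\forall\,u\in C_c^\infty(\R^n),
\end{equation}
where $W$ is any real or complex distribution. This is the condition under which $(-\Delta)^m+W$ maps the energy space boundedly into its dual.

\medskip
For $W\ge0$, the answer is Maz'ya's capacitary criterion, see \cite{AH,Ma}. It does not help when $W$ oscillates, since $|W|$ may then be far from admissible, or not defined at all. The general case was solved for $m=1$ by Maz'ya-Verbitsky \cite{MV02}: \eqref{main} holds if and only if $W={\rm div}\,\Gamma$ and the weight $|\Gamma|^2$ is admissible. Their proof divides a test function by a power of an equilibrium potential, and estimates the gradient of the quotient.

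The analogue of order $\frac12$ was obtained in \cite{MV04}. Fractional orders less than one were treated by Cascante-F\`abrega-Ortega \cite{CFO} on the line, and by Cascante-Ortega \cite{CO} for inhomogeneous spaces. Using paraproducts, Lemari\'e-Rieusset and Gala \cite{LG} characterized the multipliers from $\dot H^s$ to $\dot H^{-t}$ for $0<t<s<\frac n2$, which leaves out the case $s=t$ needed for \eqref{main}. For other integrability exponents, there are sufficient conditions, and characterizations in restricted ranges such as those where one of the spaces embeds in $L^\infty$; see \cite{BS,MS}. To our knowledge, no characterization of \eqref{main} was known for any $m\ge2$.

\medskip
Our first result gives one for all $m$. The capacities are recalled in \eqref{cap} below.

\begin{thm}\label{thm1}
Let $m\ge1$, $n>2m$ and $W\in\dD'(\R^n)$. The following are equivalent.
\begin{itemize}
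\item[(i)] The inequality \eqref{main} holds.
\item[(ii)] $W=\dD_m^*\Gamma$ for some $\Gamma\in L^2_{loc}$ (a vector field if $m$ is odd) such that
$$\int_{\R^n}|\Gamma|^2|u|^2dx\le A^2\int_{\R^n}|\dD_mu|^2dx,\qquad\forall\,u\in C_c^\infty(\R^n).$$
\item[(iii)] $W=\dD_m^*\Gamma$ for some $\Gamma\in L^2_{loc}$ such that $\int_E|\Gamma|^2dx\le A^2\Cap_{m,2}(E)$ for all compact sets $E$.
\item[(iv)] $|\langle W,v\rangle|\le A\,\Cap_{m,2}(O)^{1/2}\|\dD_mv\|_2$ for all open sets $O$ and all $v\in C_c^\infty(O)$.
\end{itemize}
The four best constants $A$ are comparable, with factors depending only on $m$ and $n$.
\end{thm}

For example, by \eqref{HR} and (ii), the exponentially large weight $\Delta\big[(1+|x|^2)^{-1}\sin e^{x_1}\big]$ satisfies \eqref{main} with $m=2$, $n\ge5$. The substance of the theorem is that every admissible weight arises in this way from a nonnegative one.

\medskip
Theorem \ref{thm1} is a special case of a result on multipliers. Let $s,t>0$ and $1<p,q<\infty$. We work in either of two settings:
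\begin{itemize}
\item[(H)] $\Lambda=(-\Delta)^{1/2}$, with $sp<n$ and $tq<n$;
\item[(I)] $\Lambda=(1-\Delta)^{1/2}$, with no restriction on the parameters.
\end{itemize}
Then $\Lambda^{-s}f=K_s*f$, where $K_s>0$ is the Riesz or the Bessel kernel. Let $X^{s,p}=K_s*L^p$, with the norm $\|K_s*f\|_{s,p}=\|f\|_p$, and let
\begin{equation}\label{cap}
\Cap_{s,p}(E)=\inf\big\{\|f\|_p^p:\ f\ge0,\ K_s*f\ge1\mbox{ on }E\big\}.
\end{equation}
Theorem \ref{thm1} refers to the capacity in (H). Denote by $\|W\|_\cM\in[0,\infty]$ the best constant in
\begin{equation}\label{bil}
|\langle W,uv\rangle|\le C\|u\|_{s,p}\|v\|_{t,q},\qquad\forall\,u,v\in C_c^\infty(\R^n).
\end{equation}
It is the norm of the multiplication by $W$ from $X^{s,p}$ to $X^{-t,q'}=(X^{t,q})^*$. We may assume that $W$ is tempered, since \eqref{bil} and each condition of Theorem \ref{thm1} bound $W$ uniformly on unit balls.

For a function $\Gamma$, let $[\Gamma]_{s,p\to r}$ be the best constant in the trace inequality
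$$\|\Gamma u\|_r\le C\|u\|_{s,p},\qquad\forall\,u\in C_c^\infty(\R^n).$$
It depends only on $|\Gamma|$. In (H), $\Gamma=\Lambda^{-t}W$ means that $\langle W,\zeta\rangle=\int\Gamma\,\Lambda^t\zeta\,dx$ for all Schwartz functions $\zeta$. We shall see that there is at most one such $\Gamma$ with finite trace constant. If there is none, we set the constant equal to $\infty$. Finally, let $\cT_1(W)$ be the best constant in
$$|\langle W,v\rangle|\le C\Cap_{s,p}(O)^{1/p}\|v\|_{t,q},\qquad O\mbox{ open},\ v\in C_c^\infty(O),$$
and define $\cT_2(W)$ by exchanging $(s,p)$ and $(t,q)$.

\begin{thm}\label{thm2}
In either setting, let $W\in\cS'(\R^n)$ and $\sigma=n\big(\frac1p+\frac1q-1\big)$.
\begin{itemize}
\item[(a)] If $\min\{s,t\}>\sigma$, then
$$\|W\|_\cM\approx[\Lambda^{-t}W]_{s,p\to q'}+[\Lambda^{-s}W]_{t,q\to p'}.$$
\item[(b)] If $\sigma\ge0$, then $\|W\|_\cM\approx\cT_1(W)+\cT_2(W)$.
\end{itemize}
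The implied constants depend only on $n,s,t,p,q$.
\end{thm}

The two cases together cover all parameters. When $q=p'$, part (a) and Maz'ya's criterion give
$$\|W\|_{X^{s,p}\to X^{-t,p}}\approx\sup_E\frac{\|\Lambda^{-t}W\|_{L^p(E)}}{\Cap_{s,p}(E)^{1/p}}+\sup_E\frac{\|\Lambda^{-s}W\|_{L^{p'}(E)}}{\Cap_{t,p'}(E)^{1/p'}},$$
where $E$ runs over the compact sets of positive capacity. This complements the theory of Strichartz and Maz'ya-Shaposhnikova \cite{MS} for smoothness indices of the same sign. For $\sigma<0$, the trace constants can be expressed by Wolff potentials \cite{COV}. Some restriction is needed in (a): in setting (I) with $s<\sigma\le s+t$, the function $W=1$ is a multiplier, although $X^{s,p}\not\subset L^{q'}$.

\medskip
Both parts follow from one criterion. Fix an even function $\varphi\ge0$ in $C_c^\infty(\{|x|<\frac18\})$ with $\int\varphi=1$, and put $\varphi_k=2^{kn}\varphi(2^k\cdot)$. Let $\K=\Z$ in (H) and $\K=\{0,1,2,\dots\}$ in (I). Define $\cP_1(W)$ as the best constant in
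\begin{equation}\label{P1}
\Big\|\Big(\sum_{k\in\K}2^{-2kt}|\varphi_k*W|^2|\varphi_k*u|^2\Big)^{1/2}\Big\|_{q'}\le C\|u\|_{s,p},\qquad\forall\,u\in X^{s,p},
\end{equation}
and $\cP_2(W)$ by exchanging $(s,p)$ and $(t,q)$.

\begin{thm}\label{thm3}
In either setting, $\|W\|_\cM\approx\cP_1(W)+\cP_2(W)$ for all $W\in\cS'(\R^n)$.
\end{thm}

A product is the sum of two paraproducts, and the difficulty is to show that they cannot cancel each other. We separate them by an identity which involves no division. Let $U$ be a positive potential, and let $\chi_j$ be a smooth truncation of $U$, equal to $1$ on $O_j=\{U>2^{j-1}\}$. If $v_j$ is supported in $O_j$ and the $\e_j$ are independent random signs, then
\begin{equation}\label{idea}
\sum_j2^jv_j=\E\Big[\Big(\sum_j\e_j2^j\chi_j\Big)\Big(\sum_j\e_jv_j\Big)\Big].
\end{equation}
The first factor is a function of $U$, and is bounded in $X^{s,p}$ by smooth truncation. For suitable $v_j$, the second is bounded in $X^{t,q}$ by Littlewood-Paley theory. The two factors are estimated separately, which is why no relation between $(s,p)$ and $(t,q)$ is needed.

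The other tools are classical. Smooth truncation goes back to Maz'ya, Adams-Polking, Adams and Dahlberg, see \cite[Section 3.3]{AH}. The telescoping sum in Section 3 is that of Bony and Meyer. The use of potentials as Muckenhoupt weights comes from \cite{MV95,MV02}. Capacitary extremals that are nearly constant on a given set are also used in \cite{ARSW}, for Hankel forms on the Dirichlet space.

Our criteria determine the best constants only up to fixed factors. We do not treat the one-sided inequality for signed $W$, nor perturbations containing derivatives of $u$; for $m=1$, see \cite{JMV} and \cite{MV06} respectively.

\medskip
Section 2 contains three lemmas on potentials. In Section 3 we establish the identity and Theorem \ref{thm3}, and in Section 4 we deduce Theorem \ref{thm2}. Theorem \ref{thm1} and further applications are given in Section 5.

\section{Preliminaries}

The indices $k,l$ run over $\K$. We write $B_k(x)$ for the open ball of center $x$ and radius $2^{-k}$, $\av_B$ for the average over $B$, and $M$ for the uncentered maximal operator. For the kernels $\beta,\varphi,\psi,\theta,P$, a subscript denotes dilation, as in $\varphi_k$. We use $P(x)=(1+|x|)^{-2n-1}$, so that
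\begin{equation}\label{PM}
P_k*|g|(y)\lesssim Mg(x)\qquad\mbox{if }|x-y|\le2^{1-k}.
\end{equation}
Since $\widehat\varphi(\xi)=\int\varphi(x)\cos(x\cdot\xi)dx>0$ for $|\xi|\le8$, there is $\theta\in\cS$ with $\widehat\theta\,\widehat\varphi=1$ for $|\xi|\le4$.

Fix a real even $\beta\in\cS$ with $\widehat\beta=1$ for $|\xi|\le1$ and $\widehat\beta=0$ for $|\xi|\ge2$. Let
$$S_kh=\beta_k*h,\qquad Q_k=S_k-S_{k-1},\qquad\widetilde Q_k=S_{k+1}-S_{k-2},$$
with the convention $S_{-1}=S_{-2}=0$ in (I). Then $\widetilde Q_kQ_k=Q_k$. The usual kernel estimates give, for all integers $L,i\ge0$,
\begin{align}
|Q_l(\varphi_k*g)|+|\widetilde Q_l(\varphi_k*g)|&\lesssim2^{-L(l-k)_+}P_{\min(k,l)}*|g|,\label{ker}\\
|\nabla^iQ_l(K_s*f)|&\lesssim2^{l(i-s)}P_l*|f|.\label{ker2}
\end{align}
We use the following standard facts, see \cite{AH,Gr}.
\begin{itemize}
\item $C_c^\infty$ is dense in $X^{s,p}$, and $\|h\|_{s,p}\approx\|(2^{ks}Q_kh)\|_{L^p(\ell^2)}$. A function $h$ for which the right side is finite belongs to $X^{s,p}$, provided that $h\in L^p$ in (I), or $h\in L^{np/(n-sp)}$ in (H).
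\item The Fefferman-Stein inequality $\|(Mg_k)\|_{L^p(\ell^2)}\lesssim\|(g_k)\|_{L^p(\ell^2)}$.
\item The strong capacitary inequality \cite[Theorem 7.1.1]{AH}: for $F\ge0$,
\begin{equation}\label{strong}
\sum_{j\in\Z}2^{jp}\Cap_{s,p}(\{K_s*F>2^j\})\lesssim\|F\|_p^p.
\end{equation}
\item Maz'ya's criterion \cite[Theorem 7.2.1]{AH}: $[\Gamma]_{s,p\to p}\approx\sup_E\|\Gamma\|_{L^p(E)}\Cap_{s,p}(E)^{-1/p}$, the supremum being over compact sets.
\end{itemize}

The first lemma applies the iteration of Rubio de Francia.

\begin{lem}\label{lemU}
Let $0\ne u=K_s*f\in X^{s,p}$, and let $r\in(1,\infty)$ satisfy $\frac1p-\frac1r<\frac sn$. There is $F\ge|f|$ with $\|F\|_p\le2\|f\|_p$ such that $U=K_s*F$ and $U_k=\varphi_k*U$ satisfy $|u|\le U$ and
\begin{gather}
MF\lesssim F,\qquad MU\lesssim U,\label{A1}\\
U_k(x)\approx P_k*U(x)\approx\inf_{B_k(x)}U\approx\big(\av_{B_k(x)}U^r\big)^{1/r},\label{Uk}\\
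U_k(y)\lesssim(1+2^k|x-y|)^nU_k(x).\label{mod}
\end{gather}
\end{lem}

We call $U$ a \emph{majorant} of $u$. Unless otherwise stated, we take $r=p$. Note that $U$ is positive and lower semicontinuous, and that $U_k\lesssim U$.

\begin{proof}
Choose $\rho\in[1,p)$ with $\rho\le r$ and $\frac1\rho-\frac1r<\frac sn$. The sublinear operator $M_\rho h=(M|h|^\rho)^{1/\rho}$ has a finite norm $N$ on $L^p$. Put
$$F=|f|+\sum_{i\ge1}(2N)^{-i}M_\rho^if.$$
Then $\|F\|_p\le2\|f\|_p$ and $MF\le M_\rho F\le2NF$. Hence $MU\le K_s*MF\lesssim U$.

Let $B=B_k(x)$. By \eqref{PM} and \eqref{A1},
$$\inf_BU\le U_k(x)\lesssim P_k*U(x)\lesssim\inf_BU.$$
With $R=1+2^k|x-y|$, we also have
$$U_k(y)\lesssim R^n\av_{B(x,2^{-k}R)}U\le R^n\inf_BMU\lesssim R^nU_k(x),$$
which is \eqref{mod}.

It remains to bound the $L^r$ average. Write $U=S_kU+\sum_{l>k}Q_lU$. On $B$ we have $|S_kU|\lesssim\inf_BU$. Let $a=\inf_BF$. For $l>k$,
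$$\av_B(P_l*F)^\rho\lesssim\av_BF^\rho\lesssim a^\rho,\qquad\sup_B\,(P_l*F)^\rho\lesssim2^{(l-k)n}\sup_BP_k*F^\rho\lesssim2^{(l-k)n}a^\rho.$$
By \eqref{ker2}, it follows that
$$\sum_{l>k}\big(\av_B|Q_lU|^r\big)^{1/r}\lesssim a\sum_{l>k}2^{-ls}2^{(l-k)n(1/\rho-1/r)}\lesssim2^{-ks}a.$$
In both settings, $K_s(z)\gtrsim2^{k(n-s)}$ for $|z|\le2^{1-k}$. Therefore $2^{-ks}a\lesssim\inf_BU$.
\end{proof}

\begin{lem}\label{lemS}
Let $(g_k)$ be a finite sequence of bounded, compactly supported functions. Suppose that $h_k\ge0$ and $P_l*|g_k|\le P_l*h_k$ for all $l\le k$, as is the case for $h_k=|g_k|$. Then
$$\Big\|\sum_k2^{-kt}\varphi_k*g_k\Big\|_{t,q}\lesssim\|(h_k)\|_{L^q(\ell^2)}.$$
\end{lem}

\begin{proof}
Call the sum $v$. By \eqref{ker} with $L>t$,
$$2^{lt}|Q_lv|\lesssim\sum_k2^{(l-k)t-L(l-k)_+}Mh_k.$$
The coefficients are summable in $l-k$. We conclude by Young's inequality in $\ell^2$ and the Fefferman-Stein inequality.
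\end{proof}

Next comes the smooth truncation lemma. We include a proof which covers both settings and all $s>0$.

\begin{lem}\label{lemT}
Let $U=K_s*F$ be as in Lemma \ref{lemU}, and let $L>s$ be an even integer. Suppose that $\Phi\in C^\infty(\R)$ vanishes on $(-\infty,0]$ and satisfies $|\Phi^{(i)}(\lambda)|\le\lambda^{1-i}$ for $\lambda>0$ and $0\le i\le L$. Then $\Phi(U)\in X^{s,p}$ and $\|\Phi(U)\|_{s,p}\lesssim\|F\|_p$.
\end{lem}

\begin{proof}
Put $\psi=\Delta^{L/2}\varphi$, $V_k=S_kU$ and
$$g_k=2^{ks}\big(|U-V_k|+2^{-kL}|\nabla^LV_k|\big).$$
Expanding $U$ into the blocks $Q_lU$ gives $g_k\lesssim\sum_l2^{-\gamma|k-l|}M(2^{ls}Q_lU)$, where $\gamma=\min(s,L-s)$. Thus $\|(g_k)\|_{L^p(\ell^2)}\lesssim\|F\|_p$.

For almost every $x$, let $\delta_k=2^{-ks}F(x)/U(x)$. We claim that, for some $\kappa>0$,
\begin{equation}\label{claim}
2^{ks}|\psi_k*\Phi(U)(x)|\lesssim Mg_k(x)+F(x)\min(\delta_k^\kappa,\delta_k^{-1}).
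\end{equation}
Since $|\Phi(U)|\le U$, the left side is always $\lesssim2^{ks}MU(x)\lesssim F(x)/\delta_k$. So it suffices to consider $\delta_k\le c_1$, with $c_1>0$ a small constant.

Fix $\tau\in(s,L)$ and let $a_i=\min(1,i/\tau)$. For $y\in B_k(x)$, $l\le k$ and $1\le i\le L$, we have by \eqref{PM}, \eqref{ker2} and \eqref{A1}
$$|\nabla^iQ_lU(y)|\lesssim2^{li}\min\{U(x),2^{-ls}F(x)\}\le2^{li}U(x)\big(2^{(k-l)s}\delta_k\big)^{a_i}.$$
As $sa_i<i$, summation over $l\le k$ yields
\begin{equation}\label{der}
2^{-ki}|\nabla^iV_k(y)|\lesssim U(x)\delta_k^{a_i}.
\end{equation}
Moreover, $|U(x)-V_k(x)|\le\sum_{l>k}|Q_lU(x)|\lesssim\delta_kU(x)$. Together with \eqref{der} for $i=1$, this shows that $V_k\ge U(x)/2$ on $B_k(x)$ if $c_1$ is small.

By the chain rule, $\nabla^L\Phi(V_k)$ is the sum of $\Phi'(V_k)\nabla^LV_k$ and of terms
$$\Phi^{(h)}(V_k)\,\nabla^{i_1}V_k\cdots\nabla^{i_h}V_k,\qquad h\ge2,\quad i_1+\dots+i_h=L.$$
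In each of them, $a_{i_1}+\dots+a_{i_h}\ge1+\kappa$ with $\kappa=\min(L/\tau-1,a_1)>0$. So \eqref{der} gives
$$2^{-kL}|\nabla^L\Phi(V_k)|\lesssim2^{-kL}|\nabla^LV_k|+U(x)\delta_k^{1+\kappa}\qquad\mbox{on }B_k(x).$$
Now \eqref{claim} follows from $|\Phi'|\le1$ and
$$\psi_k*\Phi(U)=\psi_k*\big(\Phi(U)-\Phi(V_k)\big)+2^{-kL}\varphi_k*\Delta^{L/2}\Phi(V_k).$$

The sequence $\delta_k$ is geometric, so $\sum_k\min(\delta_k^\kappa,\delta_k^{-1})^2\lesssim1$. Hence
$$\|(2^{ks}\psi_k*\Phi(U))\|_{L^p(\ell^2)}\lesssim\|F\|_p.$$
Since $\widehat\psi\ne0$ for $0<|\xi|\le8$, we have $|Q_kh|\lesssim M(\psi_k*h)$, except for $k=0$ in (I). In that case $\|Q_0\Phi(U)\|_p\lesssim\|U\|_p\le\|F\|_p$. The lemma follows.
\end{proof}

\section{A factorization identity}

Fix $\eta\in C^\infty(\R)$ with $\eta=0$ on $(-\infty,\frac14]$ and $\eta=1$ on $[\frac12,\infty)$. By a mollifier we mean a function $\varrho\ge0$ in $C_c^\infty$ with integral one. We shall use that
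\begin{equation}\label{ext}
|\langle W,(\varrho*\chi)v\rangle|\le\|W\|_\cM\|\chi\|_{s,p}\|v\|_{t,q},\qquad\forall\,\chi\in X^{s,p},\ v\in C_c^\infty.
\end{equation}
Indeed, if $\chi_i\in C_c^\infty$ tend to $\chi$ in $X^{s,p}$, then $\varrho*\chi_i\to\varrho*\chi$ locally uniformly with all derivatives.

\subsection{The identity}
Let $U$ be a majorant of $u$. By \eqref{Uk}, there is $c_0>0$ such that $c_0U_k(x)\le\inf_{B_k(x)}U$. For $j\in\Z$, define
$$E_{j,k}=\{2^j\le c_0U_k<2^{j+1}\},\qquad\widetilde U_k=\sum_j2^j\one_{E_{j,k}},\qquad O_j=\{U>2^{j-1}\}.$$
Then $\widetilde U_k\approx U_k$ and $O_j$ is open. Also
\begin{equation}\label{above}
U\ge2^j\quad\mbox{on }B_k(x),\qquad\forall\,x\in E_{j,k}.
\end{equation}
Given a finite sequence $(g_k)$ of bounded, compactly supported functions, put
\begin{equation}\label{vj}
v_j=\sum_k2^{-kt}\varphi_k*(g_k\one_{E_{j,k}}).
\end{equation}
By \eqref{above}, $v_j\in C_c^\infty(O_j)$. Since each $U_k$ is continuous and positive, $v_j=0$ outside a finite set $J$ of indices. Moreover, as $\varphi$ is even,
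\begin{equation}\label{pair}
\sum_j2^j\langle W,v_j\rangle=\sum_k\int2^{-kt}(\varphi_k*W)\,\widetilde U_k\,g_k\,dx.
\end{equation}
By the duality between $L^{q'}(\ell^2)$ and $L^q(\ell^2)$, and since $|\varphi_k*u|\le U_k$, we obtain the following reduction: $\cP_1(W)\lesssim A$ as soon as
\begin{equation}\label{goal}
\Big|\sum_j2^j\langle W,v_j\rangle\Big|\le A\|u\|_{s,p}\|(g_k)\|_{L^q(\ell^2)}\qquad\mbox{for all $u$ and $(g_k)$.}
\end{equation}

\begin{prop}\label{propI}
For $\e\in\{-1,1\}^J$, let
$$\chi_\e=\sum_{j\in J}\e_j2^j\eta(2^{-j}U),\qquad v_\e=\sum_{j\in J}\e_jv_j,$$
and let $\E$ denote the mean over $\e$. For every mollifier $\varrho$ supported close enough to the origin,
\begin{equation}\label{id}
\sum_j2^jv_j=\E\big[(\varrho*\chi_\e)\,v_\e\big].
\end{equation}
Moreover, uniformly in $J$ and $\e$,
\begin{equation}\label{bounds}
\|\chi_\e\|_{s,p}\lesssim\|u\|_{s,p},\qquad\|v_\e\|_{t,q}\lesssim\|(g_k)\|_{L^q(\ell^2)}.
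\end{equation}
\end{prop}

\begin{proof}
We have $\eta(2^{-j}U)=1$ on the open set $O_j$, which contains the compact set $\supp v_j$. As $J$ is finite, we can arrange that $\varrho*\eta(2^{-j}U)=1$ on $\supp v_j$ for all $j\in J$. Then \eqref{id} follows from $\E[\e_i\e_j]=\delta_{ij}$.

Next, $\chi_\e=\Phi(U)$ with $\Phi(\lambda)=\sum_{j\in J}\e_j2^j\eta(2^{-j}\lambda)$. Only the indices with $2^j<4\lambda$ contribute, so $|\Phi(\lambda)|\lesssim\lambda$. For $i\ge1$, at most one index contributes to $\Phi^{(i)}(\lambda)$, and it satisfies $2\lambda<2^j<4\lambda$. Hence $|\Phi^{(i)}(\lambda)|\lesssim\lambda^{1-i}$, and Lemma \ref{lemT} gives the first bound.

Finally, $v_\e=\sum_k2^{-kt}\varphi_k*\widetilde g_k$ with $\widetilde g_k=g_k\sum_{j\in J}\e_j\one_{E_{j,k}}$. For fixed $k$ the sets $E_{j,k}$ are disjoint, so $|\widetilde g_k|\le|g_k|$. Lemma \ref{lemS} gives the second bound.
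\end{proof}

\subsection{Proof of Theorem \ref{thm3}}
Apply $W$ to \eqref{id}. By \eqref{ext} and \eqref{bounds}, the estimate \eqref{goal} holds with $A=C\|W\|_\cM$. Thus $\cP_1(W)\lesssim\|W\|_\cM$, and the same holds for $\cP_2(W)$ by symmetry.

\smallskip
Conversely, assume that $\cP_1(W)$ and $\cP_2(W)$ are finite. Let $u,v\in C_c^\infty$, let $U$ be a majorant of $u$, and put
\begin{equation}\label{bk}
b_k=2^{-kt}|\varphi_k*W|.
\end{equation}
Applying \eqref{P1} to $U$, we get
\begin{equation}\label{PU}
\|(b_kU_k)\|_{L^{q'}(\ell^2)}\lesssim\cP_1(W)\|u\|_{s,p}.
\end{equation}
Let $g\in\cS$ have its spectrum in $\{|\xi|\le2^{k+1}\}$. The product $gS_ku$ has its spectrum in $\{|\xi|\le2^{k+2}\}$, so it equals $\varphi_k*\theta_k*(gS_ku)$. By \eqref{Uk} and \eqref{mod},
$$|S_ku(y)|\lesssim(1+2^k|x-y|)^nU_k(x).$$
Hence $|\theta_k*(gS_ku)|\lesssim U_kMg$, and
\begin{equation}\label{block}
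|\langle W,gS_ku\rangle|\lesssim2^{kt}\int b_kU_k\,Mg\,dx.
\end{equation}

As $k\to\infty$, $S_ku\,S_kv\to uv$ in $\cS$. In (H), we also have
$$|\langle W,S_ku\,S_kv\rangle|\lesssim2^{kt}\cP_1(W)\|u\|_{s,p}\|v\|_q\to0\qquad\mbox{as }k\to-\infty,$$
by \eqref{PU} and \eqref{block}. In both settings, telescoping therefore gives
$$\langle W,uv\rangle=\sum_k\big(\langle W,S_ku\,Q_kv\rangle+\langle W,Q_ku\,S_{k-1}v\rangle\big).$$
Using \eqref{block} with $g=Q_kv$, we find
$$\sum_k|\langle W,S_ku\,Q_kv\rangle|\lesssim\|(b_kU_k)\|_{L^{q'}(\ell^2)}\|(2^{kt}MQ_kv)\|_{L^q(\ell^2)}\lesssim\cP_1(W)\|u\|_{s,p}\|v\|_{t,q}.$$
The other terms are bounded in the same way by $\cP_2(W)\|u\|_{s,p}\|v\|_{t,q}$, using a majorant of $v$. \qed

\section{Multipliers with general exponents}

In this section we prove Theorem \ref{thm2}. We keep the notation of Section 3.

\subsection{Proof of Theorem \ref{thm2}(b)}
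Let $O\neq\emptyset$ be open, $v\in C_c^\infty(O)$, and let $f\ge0$ in $L^p$ satisfy $K_s*f\ge1$ on $O$. If $U$ is a majorant of $K_s*f$, then $\eta(U)=1$ on $O$, and $\|\eta(U)\|_{s,p}\lesssim\|f\|_p$ by Lemma \ref{lemT}. So \eqref{ext} gives $\cT_1(W)\lesssim\|W\|_\cM$. By symmetry and Theorem \ref{thm3}, it remains to prove \eqref{goal} with $A=C\cT_1(W)$.

Let $A_j=\{2^j\le U\le C_12^j\}$. If $C_1$ is large, then \eqref{Uk}, \eqref{above} and Chebyshev's inequality show that $A_j$ fills at least half of $B_k(y)$ for every $y\in E_{j,k}$. That is,
$$\one_{E_{j,k}}(y)\le2\av_{B_k(y)}\one_{A_j}.$$
For $l\le k$, we have $P_l(x-y)\approx P_l(x-z)$ when $z\in B_k(y)$. Hence, by Fubini's theorem,
$$P_l*|g_k\one_{E_{j,k}}|\lesssim P_l*(\one_{A_j}Mg_k).$$
Lemma \ref{lemS} now gives $\|v_j\|_{t,q}\lesssim\|(\one_{A_j}Mg_k)_k\|_{L^q(\ell^2)}$. The sets $A_j$ have bounded overlap, and $\sigma\ge0$ means $q\le p'$. Therefore
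$$\Big(\sum_j\|v_j\|_{t,q}^{p'}\Big)^{1/p'}\le\Big(\sum_j\|v_j\|_{t,q}^q\Big)^{1/q}\lesssim\|(g_k)\|_{L^q(\ell^2)}.$$
Since $v_j\in C_c^\infty(O_j)$, H\"older's inequality and \eqref{strong} yield
$$\sum_j2^j|\langle W,v_j\rangle|\le\cT_1(W)\sum_j2^j\Cap_{s,p}(O_j)^{1/p}\|v_j\|_{t,q}\lesssim\cT_1(W)\|u\|_{s,p}\|(g_k)\|_{L^q(\ell^2)}.$$
This completes the proof. \qed

\subsection{Weighted estimates}
From now on $r=q'$ and $s>\sigma$. The latter condition reads $\frac1p-\frac1r<\frac sn$, so we can take majorants with this exponent $r$. For a majorant $U$, write
$$\|h\|_U=\|Uh\|_r,\qquad\|(h_k)\|_U=\|(Uh_k)\|_{L^r(\ell^2)}.$$
In (H), \eqref{Uk} says that $U^r$ is an $A_1$ weight, with a uniform constant. In (I) this holds only locally, and we use a localization in the spirit of Rychkov \cite{Ry}.

\begin{lem}\label{lemW}
With constants independent of $U$, there hold
\begin{align}
\|(P_k*g_k)\|_U&\lesssim\|(g_k)\|_U,\label{W1}\\
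\|(2^{-kt}\Lambda^tQ_kh)\|_U&\lesssim\|h\|_U,\label{W2}\\
\Big\|\sum_k2^{kt}\Lambda^{-t}\widetilde Q_kg_k\Big\|_U&\lesssim\|(g_k)\|_U.\label{W3}
\end{align}
\end{lem}

\begin{proof}
The three operators are bounded on $L^r(\omega)$ for every $\omega\in A_1$, with norms controlled by the $A_1$ constant. For the first, this is the weighted Fefferman-Stein inequality \cite{AJ}. The other two are vector-valued Calder\'on-Zygmund operators, since their $k$-th symbols, rescaled by $2^k$, form a bounded set in $C_c^\infty$ and are supported in a fixed annulus (apart from $k\le1$ in (I)); see \cite{Gr}. This settles (H).

In (I), let $\omega=(U/U_0)^r$. By \eqref{Uk} and \eqref{mod}, $\omega$ satisfies the $A_1$ condition on balls of radius at most one. It is bounded below, and its averages on unit balls are bounded above. Hence $\omega\in A_1$.

Let $T$ be one of the three operators. For a unit lattice cube $I$, let $a_I$ be the value of $U_0$ at its center. If the cubes $I$ and $I'$ touch, then $U_0\approx a_I$ on both, and the bound on $L^r(\omega)$ gives
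$$\|\one_IT(\one_{I'}g)\|_U\lesssim\|\one_{I'}g\|_U.$$
Otherwise they are at a distance $d\ge1$. For $|x|\ge1$, the $k$-th kernel of $T$ is $O(2^{-k}P(x))$. Also $U\gtrsim a_{I'}$ on $I'$, and $\|\one_I\|_U\lesssim a_I\lesssim d^na_{I'}$. Therefore
$$\|\one_IT(\one_{I'}g)\|_U\lesssim a_Id^{-2n-1}\int_{I'}|g|\,dx\lesssim d^{-n-1}\|\one_{I'}g\|_U.$$
Young's inequality on $\Z^n$ completes the proof.
\end{proof}

We also note that
\begin{equation}\label{dual}
U^{-1}\Lambda^t\zeta\in L^{r'},\qquad\forall\,\zeta\in\cS.
\end{equation}
In (I), this is because $\Lambda^t\zeta\in\cS$ and $U\gtrsim_U(1+|x|)^{-n}$. In (H), we have $|\Lambda^t\zeta|\lesssim_\zeta(1+|x|)^{-n-t}$, while $U^r\in A_1$ implies $U^r\gtrsim_U(1+|x|)^{-n}$. So $\Lambda^t$ maps $L^r(U^r)$ continuously into $\cS'$.

This map is injective. That is clear in (I). In (H), $\Lambda^t\Gamma=0$ gives $Q_k\Gamma=0$ for all $k$, so $\Gamma$ is a polynomial, and the lower bound on $U^r$ forces $\Gamma=0$. Finally, by density and Fatou's lemma,
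\begin{equation}\label{Fatou}
\|\Gamma\|_U\lesssim[\Gamma]_{s,p\to r}\|u\|_{s,p}
\end{equation}
for a majorant $U$ of $u$. This proves the uniqueness of $\Lambda^{-t}W$ stated in the introduction.

\subsection{Proof of Theorem \ref{thm2}(a)}
By symmetry and Theorem \ref{thm3}, it is enough to show that
$$\cP_1(W)\approx[\Lambda^{-t}W]_{s,p\to r}.$$
Let $U$ be a majorant of $u$, and let $b_k$ be given by \eqref{bk}.

\smallskip
Suppose first that $\cP_1(W)<\infty$, and put $h_k=P_k*b_k$. Since $S_kW=S_k(\theta_k*\varphi_k*W)$, and similarly for $Q_kW$,
\begin{equation}\label{hk}
|S_kW|+|Q_kW|\lesssim2^{kt}h_k.
\end{equation}
By \eqref{Uk} and \eqref{mod}, for $C_2$ large the set $G_k=\{U\le C_2U_k\}$ fills at least half of every ball $B_k(x)$. On such a ball, $h_k$ is comparable to a constant. Hence $h_k\lesssim P_k*(h_k\one_{G_k})$. Moreover, \eqref{mod} gives $U_kh_k\lesssim M(U_kb_k)$. Using \eqref{W1}, the Fefferman-Stein inequality and \eqref{PU}, we obtain
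\begin{equation}\label{hU}
\|(h_k)\|_U\lesssim\|(h_k\one_{G_k})\|_U\lesssim\|(U_kh_k)\|_{L^r(\ell^2)}\lesssim\cP_1(W)\|u\|_{s,p}.
\end{equation}
By \eqref{W3}, \eqref{hk} and \eqref{hU}, the series
$$\Gamma=\sum_k\Lambda^{-t}Q_kW=\sum_k2^{kt}\Lambda^{-t}\widetilde Q_k(2^{-kt}Q_kW)$$
converges in $L^r(U^r)$. It converges in particular in $L^r_{loc}$, so its sum does not depend on $U$. Furthermore,
$$\|\Gamma u\|_r\le\|\Gamma\|_U\lesssim\cP_1(W)\|u\|_{s,p}.$$
In (H), \eqref{hk} and \eqref{hU} also show that $\|S_kW\|_U\to0$ as $k\to-\infty$. Thus in both settings $\Lambda^t\Gamma=\sum_kQ_kW=W$, by \eqref{dual}. We have proved $[\Lambda^{-t}W]_{s,p\to r}\lesssim\cP_1(W)$.

\smallskip
Conversely, let $W=\Lambda^t\Gamma$ with $[\Gamma]_{s,p\to r}<\infty$, and put $g_l=2^{-lt}Q_lW$. By \eqref{W2} and \eqref{Fatou},
$$\|(g_l)\|_U\lesssim[\Gamma]_{s,p\to r}\|u\|_{s,p}.$$
In (H), we have $|S_lW|\lesssim2^{lt}M\Gamma$, and $M$ is bounded on $L^r(U^r)$. So $S_lW\to0$ as $l\to-\infty$. In both settings, then, $W=\sum_l2^{lt}\widetilde Q_lg_l$ in $\cS'$. By \eqref{ker} with $L>t$,
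$$b_k\lesssim\sum_l2^{(l-k)t-L(l-k)_+}P_{\min(k,l)}*|g_l|.$$
Applying \eqref{W1} for each fixed value of $l-k$ and summing, we get $\|(b_k)\|_U\lesssim\|(g_l)\|_U$. Since $|\varphi_k*u|\le U_k\lesssim U$, this yields $\cP_1(W)\lesssim[\Gamma]_{s,p\to r}$. \qed

\section{Some applications}

\subsection{Proof of Theorem \ref{thm1}}
Take setting (H) with $s=t=m$ and $p=q=2$, so that $\sigma=0$ and $\|\dD_mu\|_2=\|u\|_{m,2}$. By polarization, the best constant in (i) is comparable to $\|W\|_\cM$. Hence (i) is equivalent to (iv) by Theorem \ref{thm2}(b), while (ii) is equivalent to (iii) by Maz'ya's criterion.

By Theorem \ref{thm2}(a), (i) holds if and only if $W=\Lambda^m\Gamma_0$ with $[\Gamma_0]_{m,2\to2}<\infty$. For even $m$, we have $\dD_m=\pm\Lambda^m$, and this is (ii).

For odd $m$, we have $\dD_m=\pm\mathcal R\Lambda^m$, where $\mathcal R=\nabla\Lambda^{-1}$ is the vector of Riesz transforms. For every majorant $U$, the weight $U^2$ is in $A_1$. So $\mathcal R$ is bounded on $L^2(U^2)$ and on $L^2(U^{-2})$, uniformly in $U$. By \eqref{Fatou} and $|u|\le U$, each Riesz transform is then bounded for the norm $[\,\cdot\,]_{m,2\to2}$. In view of \eqref{dual}, we have for $\zeta\in\cS$
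$$\int\Gamma_0\,\Lambda^m\zeta\,dx=\int\mathcal R\Gamma_0\cdot\mathcal R\Lambda^m\zeta\,dx,\qquad\int\Gamma\cdot\mathcal R\Lambda^m\zeta\,dx=-\int(\mathcal R\cdot\Gamma)\,\Lambda^m\zeta\,dx.$$
Thus we can pass from $\Gamma_0$ to $\Gamma=\pm\mathcal R\Gamma_0$, and from $\Gamma$ to $\Gamma_0=\mp\mathcal R\cdot\Gamma$. \qed

\subsection{Positive supersolutions}
Combined with the classical Schur test, Theorem \ref{thm1} shows that functions with the sign pattern of \eqref{HY} detect all the weights in \eqref{main}, provided one applies them to $|\Gamma|^2$ instead of $W$.

\begin{cor}
Let $n>2m$, and let $K_{2m}$ be the Riesz kernel. Then \eqref{main} holds for some $A$ if and only if $W=\dD_m^*\Gamma$ with $\Gamma\in L^2_{loc}$, and there are $\e>0$ and a function $f$, positive and finite a.e., such that
\begin{equation}\label{super}
f\ge\e K_{2m}*(|\Gamma|^2f).
\end{equation}
In this case $f$ can be chosen in $X^{m,2}$, with $(-\Delta)^mf\ge\e|\Gamma|^2f$ and $(-\Delta)^\ell f>0$ for $0\le\ell\le m-1$.
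\end{cor}

\begin{proof}
Let $d\nu=|\Gamma|^2dx$ and $Th=K_{2m}*(h\nu)$. Since $K_{2m}=K_m*K_m$, condition (ii) of Theorem \ref{thm1} says that $T$ has norm at most $A^2$ on $L^2(\nu)$. By Schur's test, \eqref{super} gives this with $A^2=1/\e$.

Conversely, (ii) implies that $T$ has norm at most $A^2$ on $X^{m,2}$. Take $\e A^2<1$ and a positive $g\in\cS$, and put $f=\sum_{i\ge0}(\e T)^i(K_{2m}*g)$. Then $f=K_{2m}*(g+\e|\Gamma|^2f)$, which has the required properties.
\end{proof}

\subsection{Form bounds for $(-\Delta)^s+W$}
Let $s>0$ and $n\ge1$. The relative form bound $a(W)\in[0,\infty]$ is the infimum of the numbers $a$ such that, for some $b$,
$$|\langle W,|u|^2\rangle|\le a\|(-\Delta)^{s/2}u\|_2^2+b\|u\|_2^2,\qquad\forall\,u\in C_c^\infty(\R^n).$$
For real $W$ with $a(W)<1$, the KLMN theorem defines $(-\Delta)^s+W$ as a semibounded self-adjoint operator. For $\lambda>0$, let $\Cap^\lambda$ be the capacity \eqref{cap} with $p=2$ and the kernel of $(\lambda^2-\Delta)^{-s/2}$, and set
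$$\kappa_\lambda(W)=\sup_{E\ {\rm compact}}\frac{\|(\lambda^2-\Delta)^{-s/2}W\|_{L^2(E)}}{\Cap^\lambda(E)^{1/2}}.$$

\begin{cor}
For $W\in\cS'(\R^n)$, we have $a(W)\approx\limsup_{\lambda\to\infty}\kappa_\lambda(W)$, with constants depending only on $n$ and $s$. In particular, $W$ is form bounded if and only if $\kappa_1(W)<\infty$, and it has relative bound zero if and only if $\kappa_\lambda(W)\to0$.
\end{cor}

For $s=1$, the potentials of relative bound zero were characterized in \cite{MV05}.

\begin{proof}
Let $a_\lambda$ be the best constant in $|\langle W,|u|^2\rangle|\le a_\lambda\|(\lambda^2-\Delta)^{s/2}u\|_2^2$. We apply Theorem \ref{thm2}(a) in setting (I), together with Maz'ya's criterion, to $\lambda^{-2s}W(\cdot/\lambda)$. This gives $a_\lambda\approx\kappa_\lambda(W)$, uniformly in $\lambda$. For every $\e>0$,
$$(\lambda^2+|\xi|^2)^s\le(1+\e)|\xi|^{2s}+C_\e\lambda^{2s},\qquad a|\xi|^{2s}+b\le(a+b\lambda^{-2s})(\lambda^2+|\xi|^2)^s.$$
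Hence $a(W)=\lim_{\lambda\to\infty}a_\lambda$, and $a(W)<\infty$ if and only if $a_1<\infty$.
\end{proof}

\subsection{Power weights, domains and the hyperbolic space}
Let $\Omega\subsetneq\R^n$ be open, $d={\rm dist}(\cdot,\partial\Omega)$, $\alpha\in\R$ and $m\ge1$. Consider the energy
$$\mathcal E(u)=\sum_{i=0}^m\int_\Omega d^{2(i-m)-\alpha}|\nabla^iu|^2dx.$$
Let $\{\zeta_I\}$ be a smooth partition of unity associated with the Whitney cubes $I$ of $\Omega$, with centers $x_I$ and side lengths $\ell_I$. For $W\in\dD'(\Omega)$, put
$$W_I(y)=\ell_I^{2m+\alpha}(\zeta_IW)(x_I+\ell_Iy).$$

\begin{cor}\label{corD}
The best constant in $|\langle W,|u|^2\rangle|\le C\mathcal E(u)$, $u\in C_c^\infty(\Omega)$, is comparable to
$$\sup_I\ \sup_{E\ {\rm compact}}\frac{\|(1-\Delta)^{-m/2}W_I\|_{L^2(E)}}{\Cap_{m,2}(E)^{1/2}},$$
where the capacity is that of setting {\rm (I)}.
\end{cor}

\begin{proof}
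By Theorem \ref{thm2}(a), this quantity is comparable to $\sup_I\|W_I\|_\cM$, with $s=t=m$ and $p=q=2$. Take Whitney cut-offs $\widetilde\zeta_I$ equal to one near $\supp\zeta_I$. Then
$$\langle W,|u|^2\rangle=\sum_I\langle\zeta_IW,|\widetilde\zeta_Iu|^2\rangle,\qquad\sum_I\mathcal E(\widetilde\zeta_Iu)\lesssim\mathcal E(u).$$
For $h$ supported in $\supp\widetilde\zeta_I$, we have
$$\mathcal E(h)\approx\ell_I^{n-2m-\alpha}\|h(x_I+\ell_I\cdot)\|_{m,2}^2,\qquad\langle\zeta_IW,h\rangle=\ell_I^{n-2m-\alpha}\langle W_I,h(x_I+\ell_I\cdot)\rangle.$$
This gives the upper bound for $C$. The lower bound follows by polarization from $\langle\zeta_IW,uv\rangle=\langle W,(\zeta_Iu)(\widetilde\zeta_Iv)\rangle$.
\end{proof}

By interior elliptic estimates on Whitney cubes, $\mathcal E(u)$ is comparable to $\int_\Omega d^{-\alpha}|\dD_mu|^2dx$ as soon as
$$\int_\Omega d^{-2m-\alpha}|u|^2dx\lesssim\int_\Omega d^{-\alpha}|\dD_mu|^2dx,\qquad\forall\,u\in C_c^\infty(\Omega).$$
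So this single Hardy-Rellich inequality leads to a description of all the two-sided ones for the same energy. For $m=1$ and $\alpha=0$, a reduction of this kind appears in \cite{MV02}. Corollary \ref{corD} applies in particular to the energies $\int|x|^{-\alpha}|\dD_mu|^2dx$ on $\R^n\backslash\{0\}$ studied in \cite{HY}, whenever the corresponding Rellich constant is positive.

It applies also to the hyperbolic space $\mathbb H^n$, $n\ge2$, in the ball model. There the Whitney cubes are uniformly comparable to geodesic unit balls. By the Poincar\'e inequality and interior estimates, the hyperbolic energy $\int_{\mathbb H^n}|\dD_mu|^2dv$ is therefore comparable to $\mathcal E(u)$ with $\alpha=n-2m$.

\begin{thebibliography}{99}

\bibitem{AH} D.R. Adams and L.I. Hedberg, {\it Function Spaces and Potential Theory}, Springer, 1996.

\bibitem{AJ} K.F. Andersen and R.T. John, Weighted inequalities for vector-valued maximal functions and singular integrals, {\it Studia Math.} 69 (1980/81), 19--31.

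\bibitem{ARSW} N. Arcozzi, R. Rochberg, E. Sawyer and B.D. Wick, Bilinear forms on the Dirichlet space, {\it Anal. PDE} 3 (2010), 21--47.

\bibitem{BS} A.A. Belyaev and A.A. Shkalikov, Multipliers in Bessel potential spaces with smoothness indices of different sign, {\it St. Petersburg Math. J.} 30 (2019).

\bibitem{CFO} C. Cascante, J. F\`abrega and J.M. Ortega, Bilinear forms on homogeneous Sobolev spaces, {\it J. Math. Anal. Appl.} 457 (2018).

\bibitem{CO} C. Cascante and J.M. Ortega, Bilinear forms on non-homogeneous Sobolev spaces, {\it Forum Math.} 32 (2020).

\bibitem{COV} C. Cascante, J.M. Ortega and I.E. Verbitsky, Trace inequalities of Sobolev type in the upper triangle case, {\it Proc. London Math. Soc.} 80 (2000), 391--414.

\bibitem{GM} N. Ghoussoub and A. Moradifam, Bessel pairs and optimal Hardy and Hardy-Rellich inequalities, {\it Math. Ann.} 349 (2011), 1--57.

\bibitem{Gr} L. Grafakos, {\it Classical Fourier Analysis} and {\it Modern Fourier Analysis}, 3rd ed., Springer, 2014.

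\bibitem{HY} X. Huang and D. Ye, Higher order Hardy-Rellich identities, arXiv preprint, 2024.

\bibitem{JMV} B.J. Jaye, V.G. Maz'ya and I.E. Verbitsky, Existence and regularity of positive solutions of elliptic equations of Schr\"odinger type, {\it J. Anal. Math.} 118 (2012), 577--621.

\bibitem{LG} P.G. Lemari\'e-Rieusset and S. Gala, Multipliers between Sobolev spaces and fractional differentiation, {\it J. Math. Anal. Appl.} 322 (2006), 1030--1054.

\bibitem{Ma} V.G. Maz'ya, {\it Sobolev Spaces with Applications to Elliptic Partial Differential Equations}, 2nd ed., Springer, 2011.

\bibitem{MS} V.G. Maz'ya and T.O. Shaposhnikova, {\it Theory of Sobolev Multipliers}, Springer, 2009.

\bibitem{MV95} V.G. Maz'ya and I.E. Verbitsky, Capacitary inequalities for fractional integrals, with applications to partial differential equations and Sobolev multipliers, {\it Ark. Mat.} 33 (1995), 81--115.

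\bibitem{MV02} V.G. Maz'ya and I.E. Verbitsky, The Schr\"odinger operator on the energy space: boundedness and compactness criteria, {\it Acta Math.} 188 (2002), 263--302.

\bibitem{MV04} V.G. Maz'ya and I.E. Verbitsky, The form boundedness criterion for the relativistic Schr\"odinger operator, {\it Ann. Inst. Fourier} 54 (2004), 317--339.

\bibitem{MV05} V.G. Maz'ya and I.E. Verbitsky, Infinitesimal form boundedness and Trudinger's subordination for the Schr\"odinger operator, {\it Invent. Math.} 162 (2005), 81--136.

\bibitem{MV06} V.G. Maz'ya and I.E. Verbitsky, Form boundedness of the general second-order differential operator, {\it Comm. Pure Appl. Math.} 59 (2006), 1286--1329.

\bibitem{Ry} V.S. Rychkov, Littlewood-Paley theory and function spaces with $A_p^{loc}$ weights, {\it Math. Nachr.} 224 (2001), 145--180.

\bibitem{SYZ} Y. Shaimerdenov, N. Yessirkegenov and A. Zhangirbayev, Sharp remainder formulae for general weighted Hardy and Rellich type inequalities for $1<p<\infty$, arXiv:2603.02381.

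\end{thebibliography}

\end{document}
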